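\documentclass[12pt]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}

\newcommand{\Acal}{{\mathcal A}}
\newcommand{\Bcal}{{\mathcal B}}
\newcommand{\Ccal}{{\mathcal C}}
\newcommand{\Dcal}{{\mathcal D}}
\newcommand{\Ecal}{{\mathcal E}}
\newcommand{\Mcal}{{\mathcal M}}
\newcommand{\Ocal}{{\mathcal O}}
\newcommand{\Scal}{{\mathcal S}}
\newcommand{\Tcal}{{\mathcal T}}
\newcommand{\Zcal}{{\mathcal Z}}
\newcommand{\Bbf}{{\mathbf B}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\GG}{{\mathbb G}}
\newcommand{\zfrak}{{\mathfrak z}}
\newcommand{\gfrak}{{\mathfrak g}}
\newcommand{\modd}{\text{\normalfont -mod}}
\newcommand{\pr}{{\text{\normalfont pr}}}
\newcommand{\op}{{\text{\normalfont op}}}
\newcommand{\Catc}{\widehat{\operatorname{Cat}}_{\text{\normalfont cocompl}}}

\DeclareMathOperator{\id}{id}
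\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Funct}{Funct}
\DeclareMathOperator{\RMod}{RMod}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Open}{Open}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Conn}{Conn}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\colim}{colim}

\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{corollary}[subsubsection]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{notation}[subsubsection]{Notation}
\newtheorem{construction}[subsubsection]{Construction}
\newtheorem{warning}[subsubsection]{Warning}

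\title{Centers of presentable $2$-categories and exact symplectic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a holomorphic symplectic manifold $(X,\omega)$ can carry a presheaf of $2$-periodic presentable $2$-categories whose center is the Poisson algebra $\Ocal_X$ only if $\omega$ is exact. The Kapustin--Rozansky--Saulina $2$-category therefore cannot exist with its expected center when $X$ is compact, a symplectic torus or a semisimple coadjoint orbit. No dualizability or finiteness is assumed, and $2$-categories may be replaced by objects of any presentable $3$-category defined over the ground field. In that generality we show that exactness is also sufficient for affine and Stein $X$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Rozansky--Witten theory is a three-dimensional topological field theory attached to a holomorphic symplectic manifold $(X,\omega)$ \cite{RW}. Kapustin, Rozansky and Saulina \cite{KRS, KR} proposed that its boundary conditions form a $2$-periodic linear $2$-category, which has since become a basic object of three-dimensional mirror symmetry \cite{Tel}. This $2$-category is expected to be local on $X$, so that it can be patched together from Darboux charts. It is also expected to generate the theory. Its Drinfeld center should thus be the category of line operators, which is the $2$-periodic derived category of $X$ \cite{Kap}, and its local operators should be the functions on $X$ with their Poisson bracket \cite{BBBDN}. Whether such a $2$-category exists for a general $X$ has remained open. We refer to \cite{Yiu} and \cite{SVD} for recent discussions of the patching problem.

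This paper gives a negative answer. We show that a presheaf of $2$-categories with the expected local operators, or a single $2$-category with the expected center, can only exist if the de Rham class of $\omega$ vanishes.

The argument rests on Stefanich's construction of presentable $n$-categories by iterating the passage to compact modules \cite{Ste}. That construction works uniformly over all commutative algebras, including derived square-zero extensions. Moreover, categories of modules are dualizable at each of its stages, which makes centers compatible with finite extensions of scalars. These two features allow us to differentiate an arbitrary presentable $2$-category with respect to the periodicity parameter, and to read off the result from its center.

\subsection{The exactness theorem}

Let $k$ be a field of characteristic zero and let $K=k[u^{\pm1}]$, where $u$ has cohomological degree $2$. By a \emph{$k$-linear target} we mean a cocomplete category $\Tcal$ tensored over presentable $k$-linear $2$-categories. Any presentable $k$-linear $3$-category is an example. A target has an extension of scalars $\Tcal_K$. In the basic case, $\Tcal_K$ is the category of presentable $K$-linear $2$-categories.

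An object $c$ of $\Tcal_K$ has a Drinfeld center $\Zcal(c)=\End(\id_c)$, which is an $\EE_2$-monoidal category. The endomorphisms of its unit form an $\EE_3$-algebra $\zfrak(c)$, the algebra of local operators. The cohomology of $\zfrak(c)$ carries a Poisson bracket of degree $-2$.

We let $(X,\omega)$ be either a smooth separated variety over $k$ with an algebraic symplectic form, or a complex manifold with a holomorphic symplectic form (in which case $k=\CC$). We write $\pi$ for the bivector inverse to $\omega$. An open subset is called \emph{basic} if it is affine, in the first case, or Stein, in the second.

\begin{definition}\label{def rw object}
A Rozansky--Witten object over $X$ consists of a presheaf $\Tcal$ of $k$-linear targets on $X$, an object $c$ of $\Tcal(X)_K$, and isomorphisms of graded $K$-algebras
\[
H^*\zfrak(c|_U)=\Ocal(U)[u^{\pm1}]
\]
for basic $U$. These are required to be compatible with restriction, and to identify the bracket of two functions $f,g$ with $u^{-1}\pi(df,dg)$.
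\end{definition}

The main case is that of a presheaf of presentable $K$-linear $2$-categories on $X$ with the expected local operators (example \ref{example presheaf}). The definition also allows $2$-categories enriched in a category of topological vector spaces, as would be natural when $X$ is analytic, and twists by any anomaly which is defined over $k$.

\begin{theorem}\label{teo exact}
If there exists a Rozansky--Witten object over $X$, then the class of $\omega$ in $H^2(X,\Omega_X^\bullet)$ vanishes.
\end{theorem}

\begin{example}\label{example nonexact}
Let $k=\CC$. The class of $\omega$ is nonzero in each of the following cases:
\begin{itemize}
\item $X$ is compact of dimension $2n>0$, since then $\int_X(\omega\wedge\overline\omega)^n\neq0$.
\item $X=\GG_m^{2n}$, with $n>0$ and a translation invariant symplectic form.
\item $X$ is a nonzero semisimple coadjoint orbit of a semisimple group.
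\item $X$ is a twisted cotangent bundle of $Y$ whose twisting class has nonzero image in $H^2(Y,\Omega_Y^\bullet)$.
\end{itemize}
In the last case $X$ is Zariski locally a cotangent bundle, so the obstruction lies entirely in the patching.
\end{example}

Our second result shows that, in the generality of definition \ref{def rw object}, no further obstruction is present in the affine and Stein cases.

\begin{theorem}\label{teo converse}
If $\omega=d\theta$ for a global $1$-form $\theta$, then there exists a Rozansky--Witten object over $X$. In particular, an affine or Stein $X$ admits a Rozansky--Witten object if and only if $\omega$ is exact.
\end{theorem}

\subsection{Line operators}

Locality does not need to be assumed if the whole center is known.

\begin{definition}\label{def rw category}
Let $X$ be algebraic. A Rozansky--Witten category for $X$ is a $K$-linear $\EE_2$-monoidal structure on $\QCoh(X)\otimes_kK$ with the usual unit and tensor product functor, such that for every affine open $U$ the induced bracket on $H^*\End(\Ocal_U)=\Ocal(U)[u^{\pm1}]$ is $u^{-1}\pi$.
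\end{definition}

The restriction of such a structure to $U$ exists automatically (example \ref{example smashing}). No other condition is placed on the associator or the braiding. The braided structure expected in physics was constructed on the homotopy category in \cite{RobW}, and $\EE_2$-structures of this kind are the subject of shifted deformation quantization \cite{CPTVV}. The next statement is independent of any choice of quantization.

\begin{corollary}\label{coro center}
Let $X$ be algebraic and assume that the class of $\omega$ is nonzero. Then no Rozansky--Witten category for $X$ has the form $\Zcal(c)$, for any $k$-linear target $\Tcal$ and any $c$ in $\Tcal_K$. In particular, it is not the Drinfeld center of a presentable $K$-linear $2$-category or monoidal category.
\end{corollary}

\begin{warning}
We do not construct a $2$-category of boundary conditions when $\omega$ is exact: the object in theorem \ref{teo converse} lives in an auxiliary target. We also prove no converse when the class of $\omega$ vanishes but there is no global primitive.

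Our results do not exclude $2$-categories whose center is strictly larger than the expected one. Nor do they exclude $K$-linear $3$-categories which are not defined over $k$, as may be the case for the $3$-category of Lagrangian correspondences envisaged in \cite{KR, BCR}. They do show that no functor from the latter to one of the form $\Tcal_K$ can preserve the expected centers.
\end{warning}

\subsection{Kodaira--Spencer classes}

The algebra $K$ has a derivation $u\partial_u$. Moving $c$ along it gives a first order deformation, and hence a class in $H^3\zfrak(c)$. On a basic open set this group is zero. It follows that $u\partial_u$ lifts to a derivation of the local operators which preserves the bracket $u^{-1}\pi$. Such a lift is the same as a Liouville vector field. The choice involved is a torsor over $H^2\zfrak(c)=\Ocal\cdot u$, and we show that functions act on the lifts through their Hamiltonian vector fields. This is exactly a \v{C}ech--de Rham primitive for $\omega$.

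The method applies to other derivations of the base. Using the derivations of $\CC$ over $\QQ$ we obtain the analogous statement for Chern--Simons theory at a generic level.

\begin{theorem}\label{teo quantum}
Let $\gfrak$ be a simple Lie algebra and let $q$ be a transcendental complex number. Then the derived category of integrable type $1$ representations of $U_q(\gfrak)$, with its standard braiding, is not the Drinfeld center of any presentable $\CC$-linear $2$-category.
\end{theorem}

\subsection{Relation to earlier work}

The problem of extending Rozansky--Witten theory to a point is raised in \cite{BFN}. Models for cotangent bundles and affine spaces are studied in \cite{BFN, BCR, Riv, Yiu}. The negative results known to us concern dualizability or invertibility in particular targets \cite{Ban, Riv, SVD}, and do not obstruct the existence of the $2$-category itself. Scheimbauer and Van Dyke \cite{SVD} predict that patching is obstructed by an anomaly of the symmetries of the linear theory. Theorem \ref{teo exact} establishes an obstruction to patching, given by the class of $\omega$. For Reshetikhin--Turaev theories, Freed and Teleman \cite{FT} found an obstruction to finite boundary conditions, and the theories can nevertheless be extended to a point by enlarging the target over $\CC$ \cite{FST}. By corollary \ref{coro center}, no enlargement within the class of $k$-linear targets helps in our case.

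The principle that centers control deformations is not ours. It is developed in \cite{DAGX, Fra}, and for higher categories in \cite{ChF, ChY, Iwa}. We prove the small part of it that we need, since we have no generators or t-structures at our disposal. The idea of differentiating a $2$-periodic category along $u\partial_u$ goes back to \cite{KKP}. Theorem \ref{teo quantum} is modeled on Ocneanu rigidity \cite{ENO}. The appearance of the class of $\omega$ parallels its role in deformation quantization \cite{BK} and in shifted geometric quantization \cite{Saf}.

\subsection{Organization}

Section 2 defines targets and centers, and studies the behavior of centers under base change and localization. Section 3 constructs Kodaira--Spencer classes and the derivations that arise when they vanish. Section 4 contains the proofs of the results stated above.

\subsection{Conventions and notation}

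Categories, algebras and modules are understood in the $\infty$-categorical sense of \cite{HA}. Our conventions on size are those of \cite{Ste}: $\kappa_0$ is the smallest large cardinal, and $\Catc$ consists of large categories with small colimits. Spaces and modules are allowed to be large. We write $\Ccal^{\simeq}$ for the space of objects of a category $\Ccal$, and $H^i=\pi_{-i}$. Maps of presheaves of targets, and restriction maps in them, are understood to be linear and colimit preserving.

\section{Centers in presentable higher categories}

The center of an object is not functorial for morphisms out of that object, and it need not commute with extension of scalars. The purpose of this section is to isolate two situations in which it behaves well. In \ref{subsection targets} we define targets and centers. In \ref{subsection base change} we treat extension of scalars along a finite map. In \ref{subsection localization} we show that a localization of the center of an object comes from a localization of the object.

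\subsection{Targets}\label{subsection targets}

\begin{notation}
Let $\Ecal$ be a commutative algebra in $\Catc$. The category of $\Ecal$-modules in $\Catc$ is $\kappa_0$-compactly generated, and its $\kappa_0$-compact objects form another commutative algebra in $\Catc$, denoted $\Ecal\modd_\pr$ \cite[\S5.1]{Ste}. For a commutative $k$-algebra $A$ we let $A\modd^1$ be the category of $A$-modules, and set $A\modd^{n+1}=(A\modd^n)\modd_\pr$. Thus $A\modd^2$ consists of presentable $A$-linear categories, and $A\modd^3$ of presentable $A$-linear $2$-categories.
\end{notation}

\begin{remark}\label{remark facts}
We will use the following facts from \cite[\S\S5.1--5.2]{Ste} and \cite[4.8.4.6, 4.8.4.8, 4.8.5.16]{HA}.
\begin{enumerate}[\normalfont (i)]
\item If $E$ is an algebra in $\Ecal$, then $\RMod_E(\Ecal)$ is a dualizable object of $\Ecal\modd_\pr$. Its tensor product with an $\Ecal$-module $\Mcal$ is the category of $E$-modules in $\Mcal$.
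\item The assignment $E\mapsto\RMod_E(\Ecal)$ is symmetric monoidal. In particular it takes $\EE_{m+1}$-algebras to $\EE_m$-algebras.
\item For a map $A\to A'$, the category $A'\modd^{n+1}$ is the category of $A'\modd^n$-modules in $A\modd^{n+1}$.
\end{enumerate}
\end{remark}

\begin{definition}
A $k$-linear target is a module $\Tcal$ over $k\modd^3$ in $\Catc$. For a commutative $k$-algebra $A$ we set $\Tcal_A=\Tcal\otimes_{k\modd^3}A\modd^3$. Equivalently, $\Tcal_A$ is the category of $A\modd^2$-modules in $\Tcal$.
\end{definition}

\begin{construction}\label{construction center}
Let $\Mcal$ be an $\Ecal$-module. Applying $\Ind_{\kappa_0}$ makes both $\Ecal$ and $\Mcal$ presentable in the next universe. Hence any two objects of $\Mcal$ have a Hom object in $\Ind_{\kappa_0}\Ecal$, as in \cite[\S5.3]{Ste}. For $\Ecal=A\modd^{n+1}$ these Hom objects are $A\modd^n$-modules in $\Catc$, and for $\Ecal=A\modd^1$ they are large $A$-modules. If $\Mcal$ is an $\EE_m$-algebra then the endomorphism object of its unit is an $\EE_{m+1}$-algebra, because taking endomorphisms of the unit is right adjoint to the functor of remark \ref{remark facts}(ii) \cite[4.8.5.11]{HA}.

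Starting with an object $c$ of $\Tcal_A$ we obtain in turn
\[
\End(c),\qquad \Zcal(c)=\End_{\End(c)}(\id_c),\qquad \zfrak(c)=\End_{\Zcal(c)}(1).
\]
These are an $\EE_1$-algebra over $A\modd^2$, an $\EE_2$-algebra over $A\modd^1$ and an $\EE_3$-algebra over $A$. They are functorial for maps of targets and for extension of scalars. Passing to invertible elements gives an equivalence of $\EE_3$-groups
\begin{equation}\label{eq units}
\GL_1\zfrak(c)=\Omega^3(\Tcal_A^{\simeq},c),
\end{equation}
natural in $c$. The bracket on $H^*\zfrak(c)$ is the Browder bracket, defined by the fundamental class of $\EE_3(2)\simeq S^2$.
\end{construction}

\begin{example}
For $\Tcal=k\modd^3$ we have $\Tcal_A=A\modd^3$. If $\Acal$ is a presentable $A$-linear monoidal category and $c=\RMod_\Acal(A\modd^2)$, then $\End(c)$ is the category of $\Acal$-bimodules and $\Zcal(c)$ is the Drinfeld center of $\Acal$.
\end{example}

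\begin{example}\label{example presheaf}
Let $\Tcal$ be a target. Then $U\mapsto\Funct(\Open(U)^\op,\Tcal)$ is a presheaf of targets on $X$, and its extension of scalars to $A$ is $U\mapsto\Funct(\Open(U)^\op,\Tcal_A)$. A global object $c$ is a presheaf with values in $\Tcal_A$. The algebra $\zfrak(c|_U)$ consists of compatible families of local operators over the open subsets of $U$.
\end{example}

\subsection{Base change}\label{subsection base change}

\begin{lemma}\label{lemma one step}
Let $E$ be a commutative algebra in $\Ecal$ which is dualizable as an object. Let $m$ be an object in an $\Ecal$-module $\Mcal$. Then the canonical map from $E\otimes\End(m)$ to the endomorphism object of the free $E$-module $E\otimes m$ is an equivalence.
\end{lemma}
\begin{proof}
The target of the map is $\Hom(m,E\otimes m)=\Hom(E^\vee\otimes m,m)$. This is the cotensor of $\End(m)$ by $E^\vee$, which is $E\otimes\End(m)$.
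\end{proof}

\begin{proposition}\label{prop base change}
Let $A\to A'$ be a map of commutative $k$-algebras. Let $c$ be an object of $\Tcal_A$ and let $c'$ be its image in $\Tcal_{A'}$. Then $\Zcal(c')$ is the category of $A'$-modules in $\Zcal(c)$. If $A'$ is perfect as an $A$-module, then $A'\otimes_A\zfrak(c)\to\zfrak(c')$ is an equivalence.
\end{proposition}
\begin{proof}
By remark \ref{remark facts}, $A'\modd^2$ is dualizable in $A\modd^3$ and $A'\modd^1$ is dualizable in $A\modd^2$. Applying lemma \ref{lemma one step} to $E=A'\modd^2$ and $m=c$ identifies $\End(c')$ with the category of $A'\modd^1$-modules in $\End(c)$. Its unit is the free module on $\id_c$. Applying the lemma to $E=A'\modd^1$ and $m=\id_c$ gives the first claim. If $A'$ is perfect we may apply it once more, to $E=A'$ and the unit of $\Zcal(c)$.
\end{proof}

\subsection{Localization}\label{subsection localization}

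\begin{definition}
A presheaf $U\mapsto\Bcal_U$ of $\EE_2$-algebras in $A\modd^2$ is smashing if each restriction $\Bcal_U\to\Bcal_V$ is the localization given by tensoring with an idempotent object $1\to e$ of $\Bcal_U$.
\end{definition}

In this situation $\Bcal_V$ is a retract of $\Bcal_U$ as a $\Bcal_U$-module, and $\Bcal_V\otimes_{\Bcal_U}\Bcal_V=\Bcal_V$.

\begin{example}\label{example smashing}
Let $X$ be algebraic. Suppose that $\Bcal=\QCoh(X)\otimes_kK$ is given an $\EE_2$-structure with the usual unit and tensor product functor. For each open embedding $j:U\to X$ the object $j_*\Ocal_U\otimes K$ is idempotent, as this condition does not involve the associator. The corresponding localizations are therefore $\EE_2$-monoidal \cite[2.2.1.9]{HA}. They form a smashing presheaf with $\Bcal_U=\QCoh(U)\otimes_kK$.
\end{example}

\begin{proposition}\label{prop localization}
Let $U\mapsto\Bcal_U$ be a smashing presheaf on $X$, and let $c$ be an object of $\Tcal_A$ with $\Zcal(c)=\Bcal_X$. Then $c$ extends to a presheaf $\tilde c$ with values in $\Tcal_A$, for which there is an equivalence of presheaves of $\EE_2$-algebras $\Bcal_U=\Zcal(\tilde c|_U)$.
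\end{proposition}
\begin{proof}
Let $\Bbf_U=\RMod_{\Bcal_U}(A\modd^2)$. This is a presheaf of algebras in $A\modd^3$. Write $\Bcal$ and $\Bbf$ for the values on $X$. The counit of the adjunction in construction \ref{construction center} gives a monoidal functor $\Bbf\to\End(c)$, so $c$ is a left $\Bbf$-module. We let $\tilde c$ be the presheaf
\[
U\longmapsto c_U=\Bbf_U\otimes_\Bbf c.
\]
The algebra $\Bbf_U$ acts on $\tilde c|_U$. This gives maps $\Bcal_U\to\Zcal(\tilde c|_U)$ natural in $U$, and we have to show that they are equivalences.

For $W\subseteq V$, extension of scalars $\Bbf_V\to\Bbf_W$ has a fully faithful right adjoint, namely restriction of scalars. This adjoint preserves colimits and is right $\Bbf$-linear. Tensoring with $c$, we see that the restriction $L_{VW}:c_V\to c_W$ has a right adjoint $i_{VW}$ with $L_{VW}i_{VW}=\id$. It follows that precomposition with $L_{VW}$ is fully faithful on $\Hom(c_W,d)$ for every $d$. In particular it induces equivalences
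\begin{equation}\label{eq whisker}
\Zcal(c_W)=\End(L_{VW}).
\end{equation}

We first compute $\Zcal(c_U)$. By \eqref{eq whisker} and adjunction it is $\Hom(\id_c,i_{XU}L_{XU})$. The endomorphism $i_{XU}L_{XU}$ is the image of $\Bcal_U$ under $\Bbf\to\End(c)$. For $N$ in $\Bbf$ this functor induces a map
\[
N=\Hom_\Bbf(\Bcal,N)\longrightarrow\Hom(\id_c,N\otimes_\Bcal\id_c).
\]
It is an equivalence for $N=\Bcal$ by hypothesis, and hence also for the retract $N=\Bcal_U$. So $\Bcal_U\to\Zcal(c_U)$ is an equivalence.

It remains to compare $\Zcal(\tilde c|_U)$ with $\Zcal(c_U)$. Hom objects in a functor category are ends. Hence $\Zcal(\tilde c|_U)$ is the limit of the categories $\End(L_{VW})$ over the twisted arrow category of pairs $W\subseteq V\subseteq U$. By \eqref{eq whisker}, this diagram inverts the arrows which only change $V$. It therefore descends to the localization at those arrows, which is $\Open(U)^\op$. That category has $U$ as an initial object, so the limit is $\Zcal(c_U)$.
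\end{proof}

\section{Kodaira--Spencer classes}

In this section $K$ is any graded commutative $k$-algebra, regarded as a commutative algebra with zero differential, and $\delta$ is a $k$-linear derivation of $K$ of degree zero. We fix a target $\Tcal$ and an object $c$ of $\Tcal_K$, and abbreviate $\zfrak=\zfrak(c)$.

Differentiating $c$ along $\delta$ produces a class in $H^3\zfrak$. Its vanishing does not imply that the corresponding deformation of $c$ is trivial, since deformations of higher categories need not form a formal moduli problem. We will see that it does trivialize the induced deformation of $\zfrak$. In \ref{subsection tangent} we compare the two deformation problems. In \ref{subsection connections} we obtain derivations of $H^*\zfrak$, and in \ref{subsection hamiltonians} we determine how they depend on choices.

\subsection{Tangent spectra}\label{subsection tangent}

\begin{notation}
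Let $F$ be a functor from connective perfect $k$-modules to pointed spaces, with $F(0)$ contractible. There are canonical maps $F(\Sigma^mk)\to\Omega F(\Sigma^{m+1}k)$. We let $TF$ be the spectrum associated to this prespectrum, so that
\[
\Omega^\infty TF=\colim_m\Omega^mF(\Sigma^mk).
\]
It receives a map from $F(k)$. The functor $T$ preserves fiber sequences, and takes inclusions of components to equivalences. If $\Omega^jF(V)=\Omega^\infty(M\otimes V)$ naturally in $V$ for some $k$-module $M$, then $TF=\Sigma^jM$.
\end{notation}

\begin{notation}
Let $K_V=K\oplus(K\otimes V)$ be the trivial square-zero extension. In particular $K_k=K[\epsilon]$. We let $\Def_c(V)$ be the fiber over $c$ of the map $\Tcal_{K_V}^\simeq\to\Tcal_K^\simeq$. It is pointed by the image $c_V$ of $c$ under the inclusion $K\to K_V$.

Given an $\EE_3$-algebra $R$ over $K$, or a diagram of such, we define $\Def_R(V)$ in the same way, using $\EE_3$-algebras over $K_V$.
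\end{notation}

\begin{lemma}\label{lemma tangent}
There is an equivalence $T\Def_c=\Sigma^3\zfrak$, natural for maps of targets.
\end{lemma}
\begin{proof}
By proposition \ref{prop base change} we have $\zfrak(c_V)=\zfrak\oplus(\zfrak\otimes V)$. By \eqref{eq units}, the space $\Omega^3\Def_c(V)$ is the fiber of $\GL_1(\zfrak\oplus(\zfrak\otimes V))\to\GL_1\zfrak$. The map $x\mapsto1+x$ identifies this fiber with $\Omega^\infty(\zfrak\otimes V)$, naturally in $V$.
\end{proof}

\begin{lemma}\label{lemma mono}
Let $R$ be a diagram of $\EE_3$-algebras over $K$. Then $\Def_R(k)\to\Omega^\infty T\Def_R$ is an inclusion of components.
\end{lemma}
\begin{proof}
Write $K_m=K_{\Sigma^mk}$, so that $K_m=K\times_{K_{m+1}}K$. Tensoring this pullback square with a $K_m$-module shows that the unit of the adjunction between $K_m\modd^1$ and
\[
K\modd^1\times_{K_{m+1}\modd^1}K\modd^1
\]
is an equivalence. Thus extension of scalars is a fully faithful symmetric monoidal functor into this fiber product. It remains fully faithful on diagrams of $\EE_3$-algebras. Passing to spaces of objects and taking fibers over $R$, we find that $\Def_R(\Sigma^mk)\to\Omega\Def_R(\Sigma^{m+1}k)$ is an inclusion of components. Such maps are stable under looping and under sequential composition.
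\end{proof}

\begin{construction}\label{construction flat}
Call a point $d$ of $\Def_c(V)$ \emph{flat} if, for every map $V\to W$, the map $K_W\otimes_{K_V}\zfrak(d)\to\zfrak(d_W)$ is an equivalence. Here $d_W$ is the image of $d$ in $\Def_c(W)$. The flat points form a subfunctor $\Def_c^\flat$ which is a union of components, and $d\mapsto\zfrak(d)$ defines a natural transformation $\Def^\flat_c\to\Def_\zfrak$.

Let $K\to K_V$ be any section of the augmentation. For each $V\to W$, the composite $K\to K_W$ makes $K_W$ an extension of two perfect $K$-modules. By proposition \ref{prop base change}, the extension of scalars of $c$ along the section is therefore flat. In particular the base point is flat, so $T\Def_c^\flat=T\Def_c$. We obtain a map of spectra $\Sigma^3\zfrak\to T\Def_\zfrak$.
\end{construction}

\subsection{Connections}\label{subsection connections}

\begin{definition}
Let $\varphi:K\to K[\epsilon]$ be the map $a\mapsto a+\epsilon\delta(a)$, and let $c_\delta$ be the extension of scalars of $c$ along $\varphi$. The Kodaira--Spencer class of $c$ is the image of $c_\delta$ under
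\[
\Def_c(k)\to\Omega^\infty T\Def_c=\Omega^\infty\Sigma^3\zfrak.
\]
A stable connection on $c$ is a homotopy class of paths from this point to the base point. We denote the set of stable connections by $\Conn(c)$.
\end{definition}

\begin{remark}\label{remark torsor}
The set $\Conn(c)$ is either empty or a torsor over $\pi_1\Sigma^3\zfrak=H^2\zfrak$. It is nonempty when $H^3\zfrak=0$. It is functorial for maps of targets, compatibly with the torsor structure.
\end{remark}

\begin{proposition}\label{prop derivation}
Each stable connection $\nabla$ on $c$ determines a $k$-linear endomorphism $D_\nabla$ of $H^*\zfrak$ of degree zero, with the following properties:
\begin{enumerate}[\normalfont (i)]
\item It is a derivation of both the product and the bracket, and $D_\nabla(a\cdot1)=\delta(a)\cdot1$ for $a$ in $K$.
\item If $\Phi:\Tcal\to\Tcal'$ is a map of targets, then $H^*\zfrak(c)\to H^*\zfrak(\Phi c)$ intertwines $D_\nabla$ and $D_{\Phi\nabla}$.
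\end{enumerate}
\end{proposition}
\begin{proof}
The point $c_\delta$ is flat, and its image in $\Def_\zfrak(k)$ is $K[\epsilon]\otimes_{\varphi,K}\zfrak$. By construction \ref{construction flat}, $\nabla$ gives a path from this algebra to the base point in $\Omega^\infty T\Def_\zfrak$. By lemma \ref{lemma mono}, the path lifts to $\Def_\zfrak(k)$, uniquely up to homotopy. We thus obtain an equivalence of $\EE_3$-algebras over $K[\epsilon]$
\[
K[\epsilon]\otimes_{\varphi,K}\zfrak=\zfrak\otimes_kk[\epsilon]
\]
which reduces to the identity of $\zfrak$. Composing with the canonical map from $\zfrak$ to the left hand side gives a map $\zfrak\to\zfrak\otimes_kk[\epsilon]$ of $\EE_3$-algebras over $k$. On cohomology it has the form $x\mapsto x+\epsilon D_\nabla(x)$. It preserves products and brackets, and it sends $a\cdot1$ to $\varphi(a)\cdot1$. This proves (i).

For (ii), consider the subfunctor of $\Def_c$ on those $d$ for which both $d$ and $\Phi d$ are flat. It contains $c_\delta$ and the base point, and it maps to $\Def_R$, where $R$ is the arrow $\zfrak(c)\to\zfrak(\Phi c)$. The argument above now produces a trivialization of the deformation of $R$. Its two components are the trivializations attached to $\nabla$ and to $\Phi\nabla$.
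\end{proof}

\subsection{Hamiltonians}\label{subsection hamiltonians}

\begin{proposition}\label{prop hamiltonian}
Assume that $K=k[u^{\pm1}]$. There is a sign, independent of all choices, such that
\[
D_{\nabla+f}(g)=D_\nabla(g)\pm\{f,g\}
\]
for every stable connection $\nabla$, every $f$ in $H^2\zfrak$ and every $g$ in $H^0\zfrak$.
\end{proposition}
\begin{proof}
A point of $\Omega\Def_\zfrak(V)$ is an automorphism of $\zfrak\oplus(\zfrak\otimes V)$ lifting the identity. Taking its component $\zfrak\to\zfrak\otimes V$ is natural in $V$. It therefore induces a homomorphism from $\pi_1T\Def_\zfrak$ to the $K$-linear endomorphisms of $H^*\zfrak$. Let $D_f$ be the image of $f$ under the composite of this homomorphism with
\[
H^2\zfrak=\pi_1T\Def_c\to\pi_1T\Def_\zfrak.
\]
Replacing $\nabla$ by $\nabla+f$ composes the trivialization in proposition \ref{prop derivation} with an automorphism which acts on cohomology by $\id+\epsilon D_f$. Hence $D_{\nabla+f}=D_\nabla+D_f$, and we must show that $D_f(g)=\pm\{f,g\}$. Both sides are $K$-linear in $g$, so we may multiply by $u^{-1}$ and assume that $g$ belongs to $\pi_2\zfrak$.

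We compute $D_f$ using $V=\Sigma^4k$, with generator $\eta$. Let $Y=\Tcal_{K_V}^\simeq$, based at $c_V$, and let $A=\zfrak(c_V)=\zfrak\oplus\zfrak\eta$. By \eqref{eq units} we have $\Omega^3Y=\GL_1A$, so $\pi_jA=\pi_{j+3}Y$ for $j>0$. Let $\alpha$ and $\gamma$ be the elements of $\pi_5Y$ which correspond to the elements $f\eta$ and $g$ of $\pi_2A$. By the proof of lemma \ref{lemma tangent}, $\alpha$ comes from a class in $\pi_5\Def_c(\Sigma^4k)$ which represents $f$.

The group $\Omega Y$ of automorphisms of $c_V$ acts on $A$, so $H_*(\Omega Y;k)$ acts on $\pi_*A$. By the definition of $D_f$, the Hurewicz image of $\alpha$ in $H_4(\Omega Y;k)$ sends $g$ to $\pm D_f(g)\eta$. The inclusion of the units extends to an $\Omega Y$-equivariant map of $\EE_3$-algebras
\[
\rho:C_*(\Omega^3Y;k)\longrightarrow A.
\]
It sends the Hurewicz images of $\alpha$ and $\gamma$ in $H_2(\Omega^3Y;k)$ to $f\eta$ and $g$.

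Let $w$ in $H_6(\Omega^3Y;k)$ be the Hurewicz image of the Whitehead product $[\alpha,\gamma]$ in $\pi_9Y$. We describe $w$ in two ways. First, by Cohen's comparison of Whitehead products with Browder operations \cite{Coh}, it is up to sign the Browder bracket of the Hurewicz images of $\alpha$ and $\gamma$. Hence
\[
\rho(w)=\pm\{f\eta,g\}=\pm\{f,g\}\eta.
\]
Second, the action of $\Omega Y$ on $\Omega^3Y=\Omega^2(\Omega Y)$ is by conjugation. Represent $\alpha$ by a map $S^4\to\Omega Y$ and $\gamma$ by a map $S^2\to\Omega^3Y$. The map $(s,t)\mapsto(\alpha(s)\cdot\gamma(t))\gamma(t)^{-1}$ factors through $S^4\wedge S^2$, where it is the Samelson product. So it represents $\pm[\alpha,\gamma]$. Evaluating $\alpha(s)\cdot\gamma(t)$ on the fundamental class of $S^4\times S^2$, we see that $\pm w$ is the result of acting by the Hurewicz image of $\alpha$ on that of $\gamma$. By equivariance, $\rho(w)=\pm D_f(g)\eta$.

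Comparing the two formulas proves the claim. The signs only depend on the dimensions of the spheres involved, which are fixed.
\end{proof}

\section{Rozansky--Witten objects}

We now apply the results of section 3. In \ref{subsection exactness} we take $K=k[u^{\pm1}]$ and $\delta=u\partial_u$, and prove theorem \ref{teo exact} and corollary \ref{coro center}. In \ref{subsection converse} we reverse the argument, and use a Liouville vector field to build a target over $k$. In \ref{subsection quantum} we turn to derivations of $\CC$.

\subsection{Exactness}\label{subsection exactness}

\begin{remark}\label{remark vector fields}
Basic open sets are closed under finite intersections, and every $k$-linear derivation $D$ of the ring of functions on a basic open set $U$ is a vector field. This is clear in the affine case. In the Stein case, let $\mathfrak m_x$ be the ideal of functions vanishing at $x$. Cartan's theorem B gives $\mathfrak m_x/\mathfrak m_x^2=T_x^*U$, so $f\mapsto(Df)(x)$ is a tangent vector. These vectors vary holomorphically, because global functions provide local coordinates.
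\end{remark}

\begin{proof}[Proof of theorem \ref{teo exact}]
Let $(\Tcal,c)$ be a Rozansky--Witten object, and choose a cover of $X$ by basic open sets $U_i$. The group $H^3\zfrak(c|_{U_i})$ is zero. By remark \ref{remark torsor}, we may choose a stable connection $\nabla_i$ on $c|_{U_i}$. Let $D_i$ be the corresponding derivation of $\Ocal(U_i)[u^{\pm1}]$. It satisfies $D_i(u)=u$, and by remark \ref{remark vector fields} it acts on $\Ocal(U_i)$ as a vector field $\xi_i$.

Since $D_i$ is a derivation of the bracket $u^{-1}\pi$, for all functions $f,g$ we have
\[
\xi_i(\pi(df,dg))-\pi(df,dg)=\pi(d\xi_if,dg)+\pi(df,d\xi_ig).
\]
In other words $L_{\xi_i}\pi=\pi$, and so $L_{\xi_i}\omega=-\omega$. By Cartan's formula, the $1$-form $\theta_i=-\iota_{\xi_i}\omega$ satisfies $d\theta_i=\omega$.

On $U_{ij}=U_i\cap U_j$ the stable connections form a torsor over $H^2\zfrak(c|_{U_{ij}})=\Ocal(U_{ij})u$. So we may write $\nabla_j=\nabla_i+uf_{ij}$ for a unique function $f_{ij}$. By the functoriality in remark \ref{remark torsor}, the functions $f_{ij}$ form a \v{C}ech cocycle. By proposition \ref{prop derivation}(ii), the derivation attached to the restriction of $\nabla_i$ to $U_{ij}$ agrees with $\xi_i$ on functions which extend to $U_i$. It is therefore the restriction of $\xi_i$. Proposition \ref{prop hamiltonian} now gives
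\[
\xi_j-\xi_i=\pm\{uf_{ij},-\}=\pm\pi(df_{ij},-),
\]
with a sign which does not depend on $i$ and $j$. After possibly negating all the $f_{ij}$, we conclude that
\[
d\theta_i=\omega,\qquad\theta_j-\theta_i=df_{ij},\qquad f_{ij}+f_{jl}=f_{il}.
\]
These equations say that $\omega$ is a coboundary in the \v{C}ech--de Rham complex of the cover.
\end{proof}

\begin{proof}[Proof of corollary \ref{coro center}]
Suppose that $\Zcal(c)$ is a Rozansky--Witten category. Apply proposition \ref{prop localization} to the smashing presheaf of example \ref{example smashing}. We obtain a presheaf $\tilde c$ with values in $\Tcal_K$ such that $\zfrak(\tilde c|_U)$ is the endomorphism algebra of the unit of $\QCoh(U)\otimes_kK$, naturally in $U$. By example \ref{example presheaf} and definition \ref{def rw category}, this is a Rozansky--Witten object. Theorem \ref{teo exact} then shows that the class of $\omega$ is zero.
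\end{proof}

\subsection{The converse}\label{subsection converse}

We will make use of the rational formality of the operad $\EE_3$ (see \cite{FW}). It identifies $\EE_3$-algebras in a $k$-linear presentable symmetric monoidal category with Poisson algebras whose bracket has degree $-2$. This identification is compatible with symmetric monoidal functors and with the brackets on cohomology.

\begin{notation}
Let $R$ be an $\EE_3$-algebra in a $k$-linear presentable symmetric monoidal category $\Scal$. Write $\Scal_2=\Scal\modd_\pr$ and $\Scal_3=\Scal_2\modd_\pr$. Passing to right modules three times yields an $\EE_2$-algebra in $\Scal_2$, an algebra in $\Scal_3$, and finally an $\Scal_3$-module which we denote by $\beta_\Scal(R)$. This module has a base point, the free module of rank one. By remark \ref{remark facts}, its formation commutes with extension of scalars in $\Scal$. If $\Scal=K\modd^1$, then the algebra of local operators of the base point of $\beta_\Scal(R)$ is $R$.
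\end{notation}

\begin{notation}
Let $\Dcal$ be the category of $K$-modules with a connection along $u\partial_u$. That is, $\Dcal$ consists of modules over the algebra generated by $K$ and an element $t$ of degree zero with $[t,u]=u$. We equip it with the tensor product over $K$, on which $t$ acts by the Leibniz rule. Let $\Scal=\Dcal\otimes_{k\modd^1}K\modd^1$, regarded as $K$-linear through the second factor. The forgetful functor $\Dcal\to K\modd^1$ extends to a $K$-linear symmetric monoidal functor $p:\Scal\to K\modd^1$.
\end{notation}

\begin{lemma}\label{lemma kashiwara}
The functor $p$ exhibits $K\modd^1$ as an idempotent commutative algebra in $\Scal_2$.
\end{lemma}
\begin{proof}
Let $u'$ be the generator of the second copy of $K$, and set $z=u/u'$. Then $z$ has degree zero and $[t,z]=z$. This identifies $\Scal$ with the category of $K$-modules in $D$-modules on $\GG_m$, and $p$ with the functor of derived fiber at $z=1$. By Kashiwara's lemma, $p$ is the quotient by the tensor ideal of objects on which $z-1$ is invertible. A module over this quotient is the same as an $\Scal$-module on which the ideal acts by zero. Hence the quotient is idempotent.
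\end{proof}

\begin{proof}[Proof of theorem \ref{teo converse}]
Define a vector field $\xi$ by $\iota_\xi\omega=-\theta$, so that $L_\xi\pi=\pi$. For each open set $U$ let $R(U)=\Ocal(U)[u^{\pm1}]$, with zero differential and bracket $u^{-1}\pi$. The operator $\xi+u\partial_u$ is a derivation of both the product and the bracket. Letting $t$ act by this operator makes $R$ a presheaf of Poisson algebras in $\Dcal$, and hence a presheaf of $\EE_3$-algebras in $\Dcal$. We set
\[
\Tcal(U)=\beta_\Dcal(R(U)).
\]
By restriction of scalars, this is a presheaf of $k$-linear targets. We have $\Tcal(U)_K=\beta_\Scal(R(U)\otimes_kK)$.

By lemma \ref{lemma kashiwara} and remark \ref{remark facts}(ii), $K\modd^2$ is an idempotent commutative algebra in $\Scal_3$. Its modules in $\Tcal(U)_K$ therefore form a full subcategory, whose Hom objects agree with those computed in $\Tcal(U)_K$. This subcategory is the extension of scalars of $\Tcal(U)_K$ along $p$, which is $\beta_{K\modd^1}(R(U))$.

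Let $c$ be the tensor product of $K\modd^2$ with the base point of $\Tcal(X)_K$. Then $c|_U$ is the base point of $\beta_{K\modd^1}(R(U))$. Since $p$ is $K$-linear, it follows that $\zfrak(c|_U)=R(U)$ as $\EE_3$-algebras over $K$, naturally in $U$. Thus $(\Tcal,c)$ is a Rozansky--Witten object.

If $X$ is affine or Stein, its de Rham cohomology is computed by global forms. The last assertion then follows from theorem \ref{teo exact}.
\end{proof}

\subsection{Quantum groups}\label{subsection quantum}

We finish with the case $k=\QQ$ and $K=\CC$. For a dualizable object $M$ in an $\EE_2$-monoidal category, let $s(M)$ be the composite
\[
1\to M\otimes M^\vee\to M^\vee\otimes M\to1
\]
of the coevaluation, the braiding and the evaluation.

\begin{proposition}\label{prop algebraic}
Let $\Tcal$ be a $\QQ$-linear target and let $c$ be an object of $\Tcal_\CC$ with $\zfrak(c)=\CC$. Let $M$ be a dualizable object of $\Zcal(c)$ with $\Ext^1(M,M)=0$. Then $s(M)$ is an algebraic number.
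\end{proposition}
\begin{proof}
Let $F(V)$ be the space of pairs consisting of a point $d$ of $\Def_c^\flat(V)$ and a dualizable object $M'$ of $\Zcal(d)$ lifting $M$. By proposition \ref{prop base change}, the fiber of $F(V)\to\Def^\flat_c(V)$ over the base point is the space of dualizable $K_V$-modules in $\Zcal(c)$ lifting $M$. Its loop space is the fiber of $\Aut(K_V\otimes_KM)\to\Aut(M)$, which is $\Omega^\infty(\End(M)\otimes V)$. Together with lemma \ref{lemma tangent}, this gives a fiber sequence
\[
\Sigma\End(M)\to TF\to\Sigma^3\CC.
\]
Our assumption on $M$ implies that $\pi_0TF=0$.

If $d$ is flat, the unit map $K_V\to\zfrak(d)$ is an equivalence after tensoring with $K$. Since $K_V$ is a square-zero extension, it is itself an equivalence. Hence $s(M')$ is a point of $\Omega^\infty K_V$ lifting $s(M)$. This defines a natural map $F(V)\to\Omega^\infty(\CC\otimes V)$. For $V=\QQ$, the induced map $\pi_0F(\QQ)\to\CC$ factors through $\pi_0TF$, and is therefore zero.

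Now let $\delta$ be any derivation of $\CC$. The extension of scalars of $(c,M)$ along $\varphi$ is a point of $F(\QQ)$, whose invariant is $s(M)+\epsilon\delta(s(M))$. It follows that $\delta(s(M))=0$. A complex number which is killed by all derivations is algebraic.
\end{proof}

\begin{proof}[Proof of theorem \ref{teo quantum}]
Suppose that the category in the statement is $\Zcal(c)$, for some object $c$ of $\CC\modd^3=(\QQ\modd^3)_\CC$. Since $q$ is not a root of unity, the integrable representations are semisimple. Hence $\zfrak(c)=\CC$, and every simple representation $M$ satisfies the hypotheses of proposition \ref{prop algebraic}. The number $s(M)$ is the quantum dimension of $M$ multiplied by a rational power of $q$. If $M$ is nontrivial, this is a nonconstant Laurent polynomial with integer coefficients in a root of $q$. It is therefore transcendental, which is a contradiction.
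\end{proof}

\end{document}
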